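\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\dsep}{\delta_{\mathrm{sep}}}
\newcommand{\drt}{\delta_{\mathrm{rt}}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}

\title{The Kodaira dimension of moduli of curves with a level structure}
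\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A level structure on the moduli stack of curves is a connected finite \'etale
Galois cover. We prove that in genus $g\geq 3$ every non-trivial level structure,
abelian or not, is of general type, with one exception: the moduli space of
genus $3$ curves with full level $2$, which is rational. For $g\geq 4$ we allow
any number of marked points, and the result follows from a criterion for
arbitrary finite \'etale covers: a cover is of general type as soon as a
non-separating Dehn twist fixes a small enough proportion of its sheets.
We deduce that, for $g\geq4$, all but finitely many indecomposable covers
whose monodromy group is not alternating are of general type.
\end{abstract}

\maketitle

The moduli space $M_g$ of smooth complex curves is unirational for $g\leq 14$
(see \cite{Ver}) and of general type for $g\geq 22$, by the work of Harris and
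Mumford \cite{HM}, Eisenbud and Harris \cite{EH}, and Farkas, Jensen and Payne
\cite{FJP}. Its finite covers can become of general type much earlier. This has
been established one cover at a time: for Prym curves in \cite{FL}, for even spin
curves of genus $g\geq 9$ in \cite{Far}, and for curves of genus $g\geq12$ with a
$3$-torsion bundle in \cite{CEFS}. Each case requires its own effective divisors
and its own study of singularities. The second task gets harder as the cover
grows, because new non-canonical singularities appear at the boundary \cite{CF}.

The most classical covers are the Galois ones, or \emph{level structures}. They
include the spaces $M_g[\ell]$ of curves with a symplectic basis of the
$\ell$-torsion of the Jacobian, and the non-abelian levels which originate in
\cite{DM} and are studied in \cite{Loo,PdJ,BP}. In genus $3$ the space $M_3[\ell]$ is
birational to a Siegel modular variety, and it is of general type for $\ell\geq3$
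(see \cite{Hul}). In any genus, a theorem of Brunebarbe \cite{Bru} implies that
$M_g[\ell]$ is of general type when $\ell$ exceeds a linear function of $g$.
Cadorel \cite{Cad} pointed out how little was known on the Kodaira dimension of
$M_g[\ell]$ in low genus, and gave explicit sufficient lower bounds on $\ell$.
Further cases are obtained by mapping to the spin and torsion covers above.

Here we solve the problem for all level structures at once. Let $\Gamma_{g,n}$ be
the pure mapping class group of a surface of genus $g$ with $n$ marked points.
A subgroup $H$ of finite index defines a finite \'etale cover of the stack
$\M_{g,n}$, and we write $M^H$ for its coarse space. The first result combines
Corollary \ref{cor_galois} and Theorem \ref{thm_three}.

\begin{theorem*}
Suppose that $g\geq 4$ and $n\geq0$, or that $(g,n)=(3,0)$. Let $H$ be a proper
normal subgroup of finite index in $\Gamma_{g,n}$. Then $M^H$ is of general type,
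unless it is the rational variety $M_3[2]$.
\end{theorem*}

In particular $M_g[\ell]$ is of general type for all $g\geq4$ and $\ell\geq2$.
Normality cannot simply be dropped, since the space of even spin curves is
uniruled for $g<8$ \cite{Far}. For $g\geq4$, however, it can be replaced by a
condition on a single conjugacy class. Let $\tau(H)$ be the proportion of points
of $\Gamma_{g,n}/H$ fixed by a non-separating Dehn twist. We prove the following
(see Theorem \ref{thm_density}).

\begin{theorem*}
For $g\geq4$ and $n\geq 0$ there is an explicit constant $\varepsilon_{g,n}>0$
such that $M^H$ is of general type whenever $\tau(H)<\varepsilon_{g,n}$.
This applies to every finite index subgroup containing no non-separating Dehn twist.
\end{theorem*}

Fixed point ratios are also the main tool in the genus zero problem of Guralnick
and Thompson \cite{GT,FrM}, and the criterion gives an analogous finiteness
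statement over $\M_{g,n}$ (see Theorem \ref{thm_primitive}). This is the only
place where we use the classification of finite simple groups.

\begin{theorem*}
Fix $g\geq4$ and $n\geq0$. Among the maximal subgroups $H\subset\Gamma_{g,n}$ of
finite index whose monodromy group is not isomorphic to an alternating group,
only finitely many give a variety $M^H$ which is not of general type.
\end{theorem*}

We do not know whether finiteness holds among all subgroups of finite index, and
we do not treat genus $2$ or pointed curves of genus $3$.

The proofs never describe the singularities of a compactification of $M^H$.
Instead, we test a pluricanonical form along each divisor of a smooth model.
Stable reduction along the divisor produces a stable curve with an automorphism,
and the order of the form is bounded below by a \emph{weight} which depends on this
pair and not on $H$. The weight is a logarithmic version of the Reid--Tai sum,
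increased by the vanishing of the form at the boundary. The main point is that
the amount of vanishing supplied by the theta-null divisor is enough for
\emph{every} non-trivial automorphism.

Our study of automorphisms refines the one of Harris and Mumford \cite{HM}.
The use of forms of low slope goes back to \cite{HM,Tai}. Extra vanishing at the
boundary is used by Chen, Costantini and M\"oller \cite{CCM} to compensate the
non-canonical singularities of strata of differentials. The idea of counting
the conditions imposed by weakly ramified boundary components appears in
Borisov's work on subgroups of $\Sp_4(\Z)$ \cite{Bor}.

Section \ref{sec_prel} sets up the divisor classes. Section \ref{sec_local}
introduces the weight and Section \ref{sec_aut} bounds it. The last three
sections treat genus at least $4$, genus $3$, and indecomposable covers.

\section{Preliminaries on covers and divisors}\label{sec_prel}

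We work over $\C$ and assume $g\geq3$. We write $\M\subset\Mb$ for the stacks
$\M_{g,n}\subset\Mb_{g,n}$, and we set $\Gamma=\Gamma_{g,n}$ and $d=3g-3+n$.
Divisor classes and intersection numbers are taken on stacks. Our general
references are \cite{ACG} and \cite{FM}.

\subsection{Covers and Dehn twists}
The group $\Gamma$ is the fundamental group of $\M$. It is perfect, and it is
generated by finitely many Dehn twists $T_a$ along non-separating curves $a$.
All such twists are conjugate.

For $H\subset\Gamma$ of finite index $N$, let $\M^H\to\M$ be the associated
\'etale cover, and let $\pi\colon\Mb^H\to\Mb$ be the normalization of $\Mb$ in
$\M^H$. The coarse space of $\Mb^H$ is a projective compactification of $M^H$. It
has degree $N$ over that of $\Mb$, because a general curve has no automorphisms.
We omit $\pi^*$ from the notation of divisor classes.

\begin{definition}
The \emph{twist density} $\tau(H)$ is the number of fixed points of a
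non-separating twist on $\Gamma/H$, divided by $N$. The \emph{unramified boundary}
$Z\subset\Mb^H$ is the union of the prime divisors which lie over the divisor of
curves with a non-separating node, and along which $\pi$ is generically \'etale.
\end{definition}

\begin{remark}\label{rmk_kummer}
Let $\Def(C)$ be the universal deformation space of a stable pointed curve $C$.
It is a polydisc, and the boundary has equation $\prod t_e=0$, with one
coordinate $t_e$ for each node $e$. The loop around $t_e=0$ maps to the twist
along the vanishing cycle of $e$. Every connected component of the pull-back of
$\Mb^H$ to $\Def(C)$ is a quotient of a Kummer cover $t_e=w_e^q$. If $C$ has only one
node, these components are the covers $t=w^l$, one for each cycle of length $l$
of the twist on $\Gamma/H$. Hence $Z$ has degree $\tau(H)N$ over the divisor of
curves with a non-separating node, and it is empty if $\tau(H)=0$.
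\end{remark}

\subsection{The log canonical class}
We split the boundary as $\delta=\delta_0+\dsep+\drt$. The three terms correspond
to non-separating nodes, to nodes separating two subcurves of positive genus, and
to nodes cutting off a rational tail. Thus $\drt=\sum_{|S|\geq2}\delta_{0,S}$.
The fibre of $\Omega^1_{\Mb}(\log\delta)$ at a curve $C$ with divisor of markings
$P$ is $H^0(C,\omega_C^{2}(P))$. The determinant of this bundle is
$$K+\delta=13\lambda+\sum\psi_i-\delta .$$
Let $\omega_i=\psi_i-\sum_{S\ni i}\delta_{0,S}$ be the pull-back of the cotangent
class by the $i$th map to $\Mb_{g,1}$, and put
$$A:=\tfrac14\lambda+\omega_1+\dots+\omega_n .$$
All the summands are nef and $\lambda^{3g-3}\omega_1\cdots\omega_n>0$, so $A$ is
nef and big. We denote by $\Hyp\subset\Mb_3$ the reduced closure of the
hyperelliptic locus.

\begin{definition}\label{def_B}
We define constants $c_0,c_1$ and an effective $\Q$-divisor $B$ by
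\begin{align*}
(c_0,c_1)&=(\tfrac12,4), & B&=c_0\delta_0+c_1\dsep+\drt &&\text{if } g\geq4,\\
(c_0,c_1)&=(\tfrac13,3), & B&=c_0\delta_0+c_1\dsep+\Hyp &&\text{if } (g,n)=(3,0).
\end{align*}
From now on we are always in one of these two cases.
\end{definition}

\begin{lemma}\label{lem_eff}
A positive multiple of $K+\delta-A-B$ has a non-zero section.
\end{lemma}
\begin{proof}
By \cite{Tei} (see also \cite{Far}), the closure in $\Mb_g$ of the divisor of
curves with a vanishing theta-null has class a positive multiple of
$$\Theta=(8+2^{3-g})\lambda-\delta_0-
\sum_{i=1}^{\lfloor g/2\rfloor}8(1-2^{-i})(1-2^{i-g})\delta_i .$$
For $g\geq4$, the coefficient of $\lambda$ is at most $17/2$, and the coefficients
in the sum are at least $7/2$. Therefore
$$(13\lambda-\delta)-\tfrac32\Theta-\tfrac14\lambda-\tfrac12\delta_0-4\dsep$$
is a non-negative combination of $\lambda$ and boundary divisors. This settles
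the case $n=0$. For $n>0$ we use the forgetful map $p\colon\Mb\to\Mb_g$. It pulls
back $\delta_0$ and $\dsep$ to the divisors of the same name, and
$$K+\delta=p^*(13\lambda-\delta)+\sum\omega_i+\sum(|S|-1)\delta_{0,S}.$$
In genus $3$ we have $\Hyp=9\lambda-\delta_0-3\delta_1$, and hence
$K+\delta=\lambda+\frac43\Hyp+\frac13\delta_0+3\delta_1$.
\end{proof}

\section{The local structure of pluricanonical forms}\label{sec_local}

Let $Y$ be a smooth projective variety birational to $M^H$. It has a dense open
subset $Y^\circ$ which is an open substack of $\M^H$, and so is \'etale over $\M$.
If $mB$ is integral, a section $\Phi$ of $m(K+\delta-B)$ on $\Mb^H$ restricts to an
$m$-canonical form on $Y^\circ$. In this section we estimate its order along a
prime divisor $E\subset Y$.

\subsection{The age and the weight}
The \emph{age} of a linear map of finite order with eigenvalues
$\exp(2\pi i\theta_j)$, where $0\leq\theta_j<1$, is $\sum\theta_j$. If the map
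permutes cyclically $l$ summands of dimension $r$, its age is at least $r(l-1)/2$.

An automorphism $\sigma$ of a stable pointed curve $C$ acts on $\Def(C)$. We write
$\age\sigma$ for the age of $\sigma^*$ on the fibre $H^0(C,\omega_C^2(P))$ of the
\emph{logarithmic} cotangent bundle. Depending on conventions, this is the action
of $\sigma$ or of $\sigma^{-1}$ on quadratic differentials. All our bounds hold
for both.

Let $O$ be an orbit of $l$ nodes. For $e\in O$, the automorphism $\sigma^l$
multiplies $dt_e$ at the origin by a root of unity which does not depend on $e$.
We call $o(O)$ its order. We set $c(O)=c_0$ if the nodes in $O$ are non-separating,
and $c(O)=c_1$ otherwise.

\begin{definition}[weight]
If $C$ is a stable curve without marked points and $\sigma$ is an automorphism of
$C$, we put
$$w(C,\sigma):=\age\sigma+\sum_{O}\frac{c(O)}{o(O)},$$
where $O$ runs over the orbits of nodes.
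\end{definition}

\subsection{Stable reduction along a divisor}\label{subs_red}
Take a general point of $E$, and a small polydisc $U$ around it with coordinates
$(u,v)=(u,v_2,\dots,v_d)$, such that $E=\{u=0\}$ and $U\setminus E\subset Y^\circ$.
The monodromy $\gamma$ of the family of curves on $U\setminus E$ is conjugate to
an element of $H$.

After a base change $\widetilde U\to U$ given by $u=s^r$, the family extends to a
family of stable curves, whose topological type is constant along $s=0$. Let $C$
be the central fibre. By uniqueness of stable reduction, the deck transformation
$s\mapsto\zeta s$, with $\zeta=\exp(2\pi i/r)$, acts on the extended family. We
obtain an automorphism $\sigma$ of $C$ and a classifying map
$$f\colon\widetilde U\to\Def(C),\qquad f(\zeta s,v)=\sigma f(s,v).$$
We call $(C,\sigma)$ the \emph{reduction along $E$}. For a function $z$ on
$\Def(C)$ we put $\nu(z)=\frac1r\ord_s f^*z$, and we extend $\nu$ to
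$\Q$-divisors using local equations. Comparing leading terms in $s$ gives
\begin{equation}\label{eq_cong}
\sigma^*z=\epsilon z \text{ for a unit }\epsilon
\quad\Longrightarrow\quad \exp(2\pi i\,\nu(z))=\epsilon(0).
\end{equation}
We have $\nu(t_e)>0$ for every node $e$, because the nodes persist along $s=0$.

\begin{remark}\label{rmk_mono}
The extended family is topologically trivial away from the nodes. So $\gamma$ has
a representative which agrees with $\sigma^{\pm1}$ outside annuli around the
vanishing cycles. If $\sigma=1$, then $f$ descends to $U$ and the numbers
$\nu(t_e)$ are positive integers. In that case $\gamma^{\pm1}$ is the multitwist
$\prod T_e^{\nu(t_e)}$.
\end{remark}

\begin{proposition}\label{prop_order}
Write $\Phi=F\cdot(\frac{du}{u}\wedge dv_2\wedge\dots\wedge dv_d)^m$. Then
$$\ord_E F\geq m\,(\age\sigma+\nu(B)).$$
In particular $\Phi$ is regular along $E$ if $\age\sigma+\nu(B)\geq1$. It is also
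regular along $E$ if $C$ is smooth and $\sigma=1$.
\end{proposition}
\begin{proof}
Choose a local basis $\eta_1,\dots,\eta_d$ of $\Omega^1(\log\delta)$ on $\Def(C)$
such that $\sigma^*\eta_j=\exp(2\pi i\theta_j)\eta_j$, with $0\leq\theta_j<1$.
Each $f^*\eta_j$ is a combination, with holomorphic coefficients, of the invariant
forms $du/u=r\,ds/s$ and $dv_2,\dots,dv_d$. By equivariance these coefficients are
divisible by $s^{r\theta_j}$. Hence the coefficient of
$f^*(\eta_1\wedge\dots\wedge\eta_d)$ is divisible by $s^{r\age\sigma}$.

Since $\widetilde U$ is normal and $\pi$ is finite, the map
$\widetilde U\to\Mb$ lifts to $\Mb^H$. So the pull-back of $\Phi$ is a holomorphic
multiple of $f^*\bigl(b\cdot(\eta_1\wedge\dots\wedge\eta_d)^m\bigr)$, where $b$ is an
equation of $mB$. This proves the inequality. If $C$ is smooth and $\sigma=1$, then
$f$ descends to $U$ and the $\eta_j$ are holomorphic, so $\Phi$ is holomorphic on $U$.
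\end{proof}

\begin{lemma}\label{lem_weight}
Let $(C_0,\sigma_0)$ be obtained from $(C,\sigma)$ by forgetting the markings and
stabilizing. Then $\age\sigma+\nu(B)\geq w(C_0,\sigma_0)$. If $\sigma\neq1$, then
$\sigma_0\neq1$.
\end{lemma}
\begin{proof}
The second assertion holds because the forgetful map is representable. The
equivariant inclusion $H^0(C_0,\omega_{C_0}^2)\subset H^0(C,\omega_C^2(P))$ gives
$\age\sigma\geq\age\sigma_0$. Now compose $f$ with the map to $\Def(C_0)$. For an
orbit $O$ of nodes of $C_0$, apply \eqref{eq_cong} to $z=\prod_{e\in O}t_e$.
Here $\epsilon(0)$ has order $o(O)$ and $\nu(z)>0$, so $\nu(z)\geq1/o(O)$.
Summing over the orbits, we get $\nu(c_0\delta_0+c_1\dsep)\geq\sum c(O)/o(O)$.
\end{proof}

\section{The automorphisms of stable curves}\label{sec_aut}

In this section stable curves carry no marked points. We first consider one
component, and then the whole curve.

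\subsection{The action on a component}
We start from a result of Harris and Mumford.

\begin{fact}[{\cite[p.~28]{HM}}]\label{fact_HM}
A non-trivial automorphism of a smooth curve $X$ of genus $h\geq2$ has age at least
$1$ on $H^0(2K_X)$, with three exceptions. The hyperelliptic involution in genus $2$
has age $0$. The hyperelliptic involution in genus $3$ and a bielliptic involution
in genus $2$ have age $1/2$.
\end{fact}

\begin{lemma}\label{lem_comp}
Let $X$ be a smooth connected curve of genus $h$, and let $D$ be a non-empty reduced
divisor with $2h-2+\deg D>0$. Let $\sigma$ be an automorphism of order $k\geq2$
preserving $D$, whose age $\alpha$ on $H^0(2K_X+D)$ is less than $1$.
\begin{enumerate}
\item If $\sigma$ fixes $D$ pointwise, we are in one of the following cases.
$$\begin{array}{l|c|c|c}
 &(h,\deg D)& k & \text{lower bound for }\alpha\\ \hline
\text{elliptic tail}&(1,1)&2,\ 3,\ 4,\ 6&0,\ 1/3,\ 1/2,\ 1/3\\
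\text{elliptic bridge}&(1,2)&2,\ 4&1/2,\ 3/4\\
\text{genus two tail}&(2,1)&2&1/2
\end{array}$$
\item If $k>2$ and $D$ contains an orbit of length $2$, then $(h,\deg D)=(1,2)$ and
$\alpha\geq3/4$.
\item If $D$ contains an orbit of length $4$, then $\alpha\geq1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the equivariant exact sequence
$$0\to H^0(2K_X)\to H^0(2K_X+D)\to\bigoplus_{x\in D}T_x^*X\to H^0(T_X)^*\to0 .$$

Let $h\geq2$. The last term vanishes and Fact \ref{fact_HM} gives $k=2$. Every orbit
in $D$ then adds $1/2$ to the age. So $h=2$, $D$ is a single orbit and $\alpha=1/2$.

Let $h=1$. A translation has only free orbits and $\alpha\geq(k-1)/2$. It has
therefore order $2$, and none of the three hypotheses applies to it. Otherwise
$k\in\{2,3,4,6\}$, and $\sigma$ multiplies a holomorphic $1$-form by a primitive
$k$th root of unity $\xi$. The eigenvalues on $H^0(2K_X+D)$ are then $\xi^2$,
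together with $\xi$ times the eigenvalues on $\C^D/\C$.

In case (1) the eigenvalues are $\xi^2$ and $\deg D-1$ copies of $\xi$. For $k=3$
the pair $\xi^2,\xi$ has age $1$. For $k=4$ and $k=6$ there are respectively two
fixed points and one fixed point. This gives the first two lines of the table.
In case (2) we have $k=4$ or $6$, and both $\xi^2$ and $-\xi$ occur. For $k=6$ they
have age $1$. For $k=4$ they have age at least $3/4$, and a further orbit would add
the eigenvalue $\xi$, bringing the age above $1$. In case (3) we have $k=4$ and
$\xi^2=-1$.

Let $h=0$. Then $\sigma$ has two fixed points and its other orbits are free. Since
$\deg D\geq3$, cases (1) and (2) do not occur. In case (3) we have $k=4$. The
eigenvalue $-1$ appears in $\bigoplus T_x^*X$, but not in $H^0(T_X)^*$, where the
eigenvalues are $1$ and $\pm i$.
\end{proof}

\subsection{Rigid pairs}
We adapt the smoothing argument of \cite{HM}, which is also used in \cite{Lud}.

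\begin{definition}
A pair $(C,\sigma)$ is \emph{rigid} if $o(O)>1$ for every orbit $O$ of nodes. The
\emph{smoothing} of an arbitrary pair is the pair $(C',\sigma')$ given by a general
point of the fixed locus of $\sigma$ in $\Def(C)$.
\end{definition}

The fixed locus is smooth, and $t_e$ vanishes identically on it exactly when the
orbit of $e$ has $o>1$. The age and the numbers $o(O)$ of the surviving orbits are
constant along this locus. A surviving node is separating in $C'$ if and only if
it is separating in $C$. Hence $(C',\sigma')$ is rigid and
\begin{equation}\label{eq_smooth}
w(C,\sigma)=w(C',\sigma')+\sum_{o(O)=1}c(O).
\end{equation}
If $\sigma\neq1$ then $\sigma'\neq1$, because the automorphism scheme of a family of
stable curves is finite and unramified over the base.

\begin{proposition}\label{prop_rigid}
Let $(C,\sigma)$ be a rigid pair of genus $g\geq3$, with $\sigma\neq1$ and
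$\age\sigma<1$. Then one of the following holds.
\begin{enumerate}
\item The curve $C$ is smooth of genus $3$, and $\sigma$ is the hyperelliptic involution.
\item The automorphism $\sigma$ fixes every component and every branch of every node.
The components on which it acts non-trivially are smooth, and they appear in the
table of Lemma \ref{lem_comp}.
\end{enumerate}
\end{proposition}
\begin{proof}
If $C$ is smooth we apply Fact \ref{fact_HM}. Otherwise, let $X$ run over the
components of the normalization, and let $D_X\subset X$ be the preimage of the nodes.
Double residues give an exact sequence
$$0\to\bigoplus_X H^0(2K_X+D_X)\to H^0(C,\omega_C^2)\to\C^{\{\text{nodes}\}}\to0,$$
whose last term is a permutation representation.

\smallskip
\emph{Step 1.} An orbit of $l$ nodes contributes $(l-1)/2$ to the age. So all nodes
are fixed, except possibly for one \emph{exchanged pair}, which contributes $1/2$.

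Suppose that a node is fixed and that its branches are swapped. In suitable
coordinates on the branches, $\sigma^*x=y$ and $\sigma^*y=\epsilon x$. Then $\sigma$
multiplies the smoothing parameter $xy$ by $\epsilon$, and $\epsilon\neq1$ by
rigidity. Thus $\sigma^2$ fixes both branches and acts non-trivially on each.

\smallskip
\emph{Step 2.} We show that every component is fixed. Suppose that $\sigma X\neq X$,
and let $h$ be the genus of $X$. The orbit of $X$ contributes at least
$(3h-3+\deg D_X)/2$.

Assume that there is no exchanged pair. Then $3h-3+\deg D_X\leq1$. Every node on $X$
joins $X$ to $\sigma X$ and has its branches swapped, so $C=X\cup\sigma X$. By
Step~1, $\sigma^2$ is a non-trivial automorphism of $X$ fixing $D_X$ pointwise.
This excludes $h=0$. Hence $(h,\deg D_X)=(1,1)$ and $g=2$, a contradiction.

Assume that there is an exchanged pair. Then $h=0$ and $\deg D_X=3$. The pair has
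only four branches, so at most two of them lie on $X$, and some point of $D_X$
belongs to a fixed node. By Step~1, $\sigma^2$ fixes this point and is non-trivial on
$X$. It must therefore swap the other two points of $D_X$. These lie in an orbit of
length $4$, which consists of all the branches of the exchanged pair. So $C$ has two
rational components and three nodes, and again $g=2$.

\smallskip
\emph{Step 3.} We show that every branch is fixed. Let $e$ be a node whose branches
are moved. Then $\sigma^2$ is non-trivial on some component $X$ through $e$. This
follows from Step~1 if $e$ is fixed, and from rigidity if $e$ is in the exchanged
pair. The branch of $e$ on $X$ has an orbit of length $2$ or $4$.

If the length is $4$, there is an exchanged pair, and Lemma \ref{lem_comp}(3) gives
$\age\sigma\geq1$. If the length is $2$, Lemma \ref{lem_comp}(2) shows that $X$ is
elliptic, has $\deg D_X=2$ and contributes at least $3/4$. There is then no exchanged
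pair, so the two points of $D_X$ are glued to each other and $g=2$. Both cases are
impossible.

We conclude by Lemma \ref{lem_comp}(1). The two points of an elliptic bridge are not
glued to each other, since $g\geq3$.
\end{proof}

\subsection{The lower bound for the weight}

\begin{theorem}\label{thm_weight}
Let $\sigma\neq1$ be an automorphism of a stable curve $C$ of genus $g$. If $g\geq4$,
then $w(C,\sigma)\geq1$. If $g=3$ and $w(C,\sigma)<1$, then one of the following holds.
\begin{enumerate}
\item The smoothing of $(C,\sigma)$ is a smooth curve with its hyperelliptic involution.
\item The curve $C$ has a smooth elliptic component on which $\sigma$ acts with order
at least $3$, fixing its nodes.
\item The curve $C$ has a smooth elliptic bridge with non-separating nodes, on which
$\sigma$ acts with order $2$, fixing both nodes.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $\age\sigma<1$. First let $(C,\sigma)$ be rigid, and as in
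Proposition \ref{prop_rigid}(2). For each node, $o$ divides the least common multiple
of the orders of $\sigma$ on the two branches. In particular $o$ divides $12$.

Suppose that $C$ has a separating node. If this node has $o=6$, an adjacent component
contributes at least $1/3$ to the age. If it has $o=12$, the two adjacent components
contribute at least $1/3+1/2$. In the other cases $o\leq4$. Thus
\begin{equation}\label{eq_sep}
w(C,\sigma)\geq\min\Bigl(\frac{c_1}4,\ \frac13+\frac{c_1}6,\ \frac56+\frac{c_1}{12}\Bigr).
\end{equation}

Suppose that $C$ has no separating node. Then $\sigma$ acts non-trivially only on
elliptic bridges. Each of them contributes at least $1/2$, so there is exactly one.
If $\sigma$ has order $k$ on it, both its nodes have $o=k$. Taking $k=2$ and $k=4$,
we get
\begin{equation}\label{eq_nonsep}
w(C,\sigma)\geq\min\Bigl(\frac12+c_0,\ \frac34+\frac{c_0}2\Bigr).
\end{equation}

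For $g\geq4$ we have $(c_0,c_1)=(\frac12,4)$, and both minima are equal to $1$. By
\eqref{eq_smooth} the bound extends to pairs which are not rigid.

For $g=3$ we have $(c_0,c_1)=(\frac13,3)$, and both minima are at least $3/4$. Assume
that $w(C,\sigma)<1$ and that we are not in case (1). Each term of the sum in
\eqref{eq_smooth} is at least $1/3$, so $(C,\sigma)$ is itself rigid. If it has a
separating node, then $o\geq4$ for this node, and we are in case (2). Otherwise the
elliptic bridge found above puts us in case (2) or (3).
\end{proof}

\section{The Kodaira dimension of $M^H$ for $g\geq4$}

Throughout this section $g\geq4$, and $H\subset\Gamma$ is any subgroup of finite
index $N$.

\subsection{The extension of pluricanonical forms}

\begin{theorem}\label{thm_ext}
Let $m$ be a positive even integer. Let $\Phi$ be a section of $m(K+\delta-B)$ on
$\Mb^H$ which vanishes to order at least $m/2$ along $Z$. Then $\Phi$ is a regular
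$m$-canonical form on every smooth projective model $Y$ of $M^H$.
\end{theorem}
\begin{proof}
Let $E\subset Y$ be a prime divisor, with reduction $(C,\sigma)$. If $\sigma\neq1$,
then $\age\sigma+\nu(B)\geq1$ by Lemma \ref{lem_weight} and Theorem
\ref{thm_weight}, and we apply Proposition \ref{prop_order}.

If $\sigma=1$, the numbers $\nu(t_e)$ are positive integers. The same proposition
applies, unless $C$ is singular and $\nu(B)<1$. In that case $C$ has exactly one node,
this node is non-separating, and its parameter has $\nu(t)=1$. By Remark
\ref{rmk_kummer}, the map $U\to\Def(C)$ lifts to a sheet $t=w^l$ of $\Mb^H$, and
$\nu(t)=1$ forces $l=1$. So $t$ is an equation of $Z$ on this sheet. The vanishing of
$\Phi$ along $Z$ adds $m/2$ to the bound $m\nu(B)=m/2$ of Proposition
\ref{prop_order}. Hence $\Phi$ is regular along $E$.
\end{proof}

\subsection{The conditions imposed by the unramified boundary}
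Let $\mathcal D=[\Mb_{g-1,n+2}/\mathfrak S_2]$ be the normalization of $\delta_0$.
The conormal bundle of the unramified map $\mathcal D\to\Mb$ has class
$\psi'=\psi_{n+1}+\psi_{n+2}$, which is nef and big. We define
$$\varepsilon_{g,n}:=\frac{2\int_{\Mb}A^d}
{d\int_{\mathcal D}(A+\frac12\psi')^{d-1}}>0 .$$
Recall that $Y$ is of general type when its volume
$\vol(Y)=\limsup d!\,h^0(mK_Y)/m^d$ is positive.

\begin{theorem}\label{thm_density}
If $Y$ is a smooth projective model of $M^H$, then
$$\vol(Y)\geq N\Bigl(1-\frac{\tau(H)}{\varepsilon_{g,n}}\Bigr)\int_{\Mb}A^d .$$
In particular $M^H$ is of general type if $\tau(H)<\varepsilon_{g,n}$.
\end{theorem}
\begin{proof}
Let $m$ be sufficiently divisible. Denote by $V_j\subset H^0(\Mb^H,mA)$ the space of
sections vanishing to order at least $j$ along $Z$. By Lemma \ref{lem_eff} and Theorem
\ref{thm_ext}, multiplication by a non-zero section of $m(K+\delta-A-B)$ embeds
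$V_{m/2}$ in $H^0(Y,mK_Y)$. As $A$ is nef, asymptotic Riemann--Roch
\cite[\S1.4]{Laz} gives
$$\dim V_0=N\,\frac{m^d}{d!}\int_{\Mb}A^d+O(m^{d-1}).$$

If $Z$ is empty we are done. Otherwise its normalization $\widetilde Z$ is finite of
degree $\tau(H)N$ over $\mathcal D$. The coefficient of order $j$ of a section
$F\in V_j$ is a rational section of $mA+j\psi'$ on $\widetilde Z$, and we claim that
it is regular. A point of $\widetilde Z$ determines a local component of $\Mb^H$ over
some $\Def(C)$, and a node $e$ such that this component is generically unramified
along $t_e=0$. The function $t_e$ generates the conormal bundle. On a Kummer cover as
in Remark \ref{rmk_kummer}, the quotient $F/t_e^j$ is holomorphic. Its restriction to
$t_e=0$ is therefore locally bounded, and the claim follows by normality. We obtain
injections
$$V_j/V_{j+1}\hookrightarrow H^0(\widetilde Z,mA+j\psi').$$

Fix $q>0$ such that $q\psi'$ has a non-zero section on $\mathcal D$. For $j<m/2$,
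multiplication by a power of this section embeds the right-hand side in
$H^0(\widetilde Z,m(A+\frac12\psi')+i\psi')$ for some $0\leq i<q$. We apply asymptotic
Riemann--Roch on the coarse space of $\widetilde Z$, to the nef class $A+\frac12\psi'$
and to the finitely many rank one sheaves given by the $i\psi'$. Uniformly in $j<m/2$,
$$\dim V_j/V_{j+1}\leq\tau(H)N\,\frac{m^{d-1}}{(d-1)!}
\int_{\mathcal D}(A+\tfrac12\psi')^{d-1}+O(m^{d-2}).$$
Subtracting these $m/2$ terms from $\dim V_0$ gives the theorem.
\end{proof}

\begin{corollary}\label{cor_galois}
Let $g\geq4$ and $n\geq0$. If $H$ contains no non-separating Dehn twist, then $M^H$ is
of general type. This is the case for every proper normal subgroup of finite index.
\end{corollary}
\begin{proof}
The non-separating twists form one conjugacy class, so the hypothesis means
$\tau(H)=0$. This class generates $\Gamma$, so it meets no proper normal subgroup.
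\end{proof}

\section{The level structures of genus $3$}

In this section $(g,n)=(3,0)$. We write $\Gamma[2]$ for the kernel of
$\Gamma\to\Sp_6(\mathbb F_2)$. The corresponding space $M_3[2]$ is birational to the
moduli space of seven ordered points in the plane, and so it is rational
\cite[Chapter IX]{DO}. Two of the exceptions in Theorem \ref{thm_weight} will be
excluded by the next lemma, which is a form of the well-suited curve criterion of
Lanier and Margalit \cite{LM}.

\begin{lemma}\label{lem_suited}
Let $H\subset\Gamma$ be a proper normal subgroup. Let $a,b$ be simple closed curves
which either meet transversally in one point, or are disjoint with connected
complement. Then $T_a\neq T_b^{\pm1}$ in $\Gamma/H$. In particular no element of $H$
sends $a$ to $b$.
\end{lemma}
\begin{proof}
Suppose that the twists along two curves meeting once commute in $\Gamma/H$. By the
braid relation they are equal there, and by conjugation the same holds for every
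such pair. The Humphries generators then all have the same image, so $\Gamma/H$ is
cyclic. This is impossible because $\Gamma$ is perfect, and the first case follows.

In the second case, choose a curve $c$ which meets $a$ once and is disjoint from $b$.
In $\Gamma/H$, the twist $T_c$ commutes with $T_b$ but not with $T_a$.
\end{proof}

\begin{theorem}\label{thm_three}
Let $H\subset\Gamma_{3,0}$ be a proper normal subgroup of finite index, different from
$\Gamma[2]$. Then $M^H$ is of general type.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_eff} the class $K+\delta-B$ is big, so it suffices to show that the
sections of its multiples on $\Mb^H$ are regular on $Y$. Suppose that one of them has a
pole along $E$. Let $(C,\sigma)$ be the reduction along $E$, and let $\gamma\in H$ be the
monodromy. By Proposition \ref{prop_order} we have $\age\sigma+\nu(B)<1$, and $C$ is
singular if $\sigma=1$. If $\sigma\neq1$, Lemma \ref{lem_weight} puts us in one of the
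three cases of Theorem \ref{thm_weight}.

\smallskip
\emph{Step 1.} In case (1) we have $\age\sigma=1/2$. The fixed locus of $\sigma$ in
$\Def(C)$ is a hypersurface $\{z=0\}$ contained in $\Hyp$, with $\sigma^*z=-z$. By
\eqref{eq_cong}, $\nu(B)\geq\nu(z)\geq1/2$, which is a contradiction.

\smallskip
\emph{Step 2.} In case (2) the elliptic component is $\C/\Z[\xi]$, and $\sigma$ acts on
it as a root of unity $\xi$ of order $3$, $4$ or $6$. Let $a$ be a horizontal closed
geodesic avoiding the nodes. Since $1,\xi$ is a basis of the lattice, $a$ meets
$\sigma(a)$ once.

In case (3) we identify the bridge with $\mathbb R^2/\Z^2$, so that $\sigma=-1$ and the
nodes are at $(0,0)$ and $(\frac12,0)$. Let $a=\{x=\frac14\}$. The curves $a$ and
$\sigma(a)$ are disjoint, and they cut the bridge into two annuli with one node each.
The rest of $C$ is connected, because these nodes are non-separating. So
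$a\cup\sigma(a)$ does not separate a nearby smooth fibre.

By Remark \ref{rmk_mono}, in both cases $\gamma^{\pm1}$ sends $a$ to $\sigma(a)$. This
contradicts Lemma \ref{lem_suited}.

\smallskip
\emph{Step 3.} It remains to consider $\sigma=1$. From $\nu(B)<1$ we see that all nodes
are non-separating and that $\sum\nu(t_e)\leq2$. So $\gamma^{\pm1}$ is $T_a$, $T_a^2$ or
$T_aT_b$, where $a$ and $b$ are distinct vanishing cycles.

In the first two cases $H$ contains the squares of all non-separating twists. By a
theorem of Humphries \cite{Hum}, these generate $\Gamma[2]$. Since
$\Sp_6(\mathbb F_2)$ is simple, $H$ is then $\Gamma[2]$ or $\Gamma$, against our
assumption.

In the last case $a\cup b$ separates the surface, by Lemma \ref{lem_suited}. So $C$
consists of two elliptic curves meeting at two points. Each of them has an involution
with rational quotient which exchanges these points, and hence $C$ lies in $\Hyp$. As
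$f$ descends to $U$, we get $\nu(B)\geq\nu(\Hyp)\geq1$, a last contradiction.
\end{proof}

\section{The indecomposable covers}

The \emph{monodromy group} of $H$ is the image $Q$ of $\Gamma$ in the symmetric group of
$\Gamma/H$. It is primitive exactly when $H$ is maximal, that is when the cover has no
non-trivial intermediate cover. There are infinitely many such $H$ with non-alternating
monodromy group, for instance the preimages of the maximal subgroups of the groups
$\mathrm{PSp}_{2g}(\mathbb F_p)$. We need two estimates on characters.

\begin{fact}\label{fact_char}
There is an absolute constant $c>0$ with the following property. Let $S$ be a finite
simple group of Lie type of rank $\rho$, let $\chi$ be a non-trivial irreducible
character, and let $x\in S$ have conjugacy class $x^S$. Then
$$\frac{|\chi(x)|}{\chi(1)}\leq\chi(1)^{-c\log|x^S|/\log|S|}
\qquad\text{and}\qquad\chi(1)\geq|S|^{c/\rho}.$$
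The first inequality is \cite[Theorem A]{LT}. The second follows from the bounds of
Landazuri and Seitz \cite{LS}.
\end{fact}

\begin{proposition}\label{prop_group}
Fix $k\geq1$ and $\varepsilon>0$. Let $Q$ be a non-trivial perfect primitive permutation
group on a finite set $\Omega$, not isomorphic to an alternating group. Suppose that $Q$
is generated by $k$ elements, each fixing at least $\varepsilon|\Omega|$ points. Then
$|\Omega|$ is bounded in terms of $k$ and $\varepsilon$.
\end{proposition}
\begin{proof}
Non-trivial normal subgroups of $Q$ are transitive. In particular the centre is trivial,
since otherwise $Q$ would be abelian. Let $G$ be a minimal normal subgroup.

\smallskip
\emph{Step 1.} Suppose that $G$ is regular, which is automatic if it is abelian. If $x$
has a fixed point, its fixed points form one orbit of the centralizer $C_G(x)$. So each
generator has $[G:C_G(x)]\leq1/\varepsilon$. These $k$ centralizers have trivial
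intersection, and hence $|\Omega|=|G|\leq\varepsilon^{-k}$.

\smallskip
\emph{Step 2.} Suppose that $G=S_1\times\dots\times S_r$, with $r\geq2$ and all factors
isomorphic to a non-abelian simple group $S$. Write $S_J=\prod_{j\in J}S_j$. The group
$Q$ permutes the factors transitively, so some generator $x$ moves at least $r/k$ of
them. We can then find a set $I$ of at least $r/(3k)$ indices with $I\cap xI=\emptyset$.

Let $F$ be the fixed set of $x$. For $y\in S_I$, the element $y^{-1}\cdot xyx^{-1}$ fixes
$F\cap y^{-1}F$ pointwise. By the Cauchy--Schwarz inequality, the average size of this
set over $y\in S_I$ is at least $\varepsilon^2|\Omega|$. On the other hand, take an
irreducible constituent $\chi\otimes\chi'$ of $\C^\Omega$ under $S_I\times S_{xI}$. The
average of $\chi(y^{-1})\chi'(xyx^{-1})$ is $0$ or $1$, and it is $1$ only if the
constituent has dimension $\chi(1)^2$. Therefore
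\begin{equation}\label{eq_avg}
\varepsilon^2\leq\sum_\chi\frac{p_\chi}{\chi(1)^2},
\end{equation}
where $p_\chi|\Omega|$ is the dimension of the $\chi$-isotypic part of $\C^\Omega$
under $S_I$.

For non-empty $J$, the group $S_J$ is normal in the transitive group $G$. So its orbits
have a common length $l_J$, and its invariants have dimension $|\Omega|/l_J$. The kernel
of its action on an orbit is a product of factors. It is thus normal in $G$ and has a
fixed point, so it is trivial. This gives $l_J!\geq|S|^{|J|}$.

Let $e(S)\geq2$ be the least degree of a non-trivial irreducible character of $S$. Take
disjoint non-empty subsets $J_1,\dots,J_b$ of $I$. A character $\chi$ which is
non-trivial on every $S_{J_i}$ has degree at least $e(S)^b$. So \eqref{eq_avg} yields
$$\varepsilon^2\leq\sum_{i=1}^b\frac1{l_{J_i}}+\frac1{e(S)^{2b}} .$$
By Jordan's theorem $e(S)$ tends to infinity with $|S|$, so the case $b=1$ bounds $|S|$.
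Next fix $b$ with $4^{-b}<\varepsilon^2/2$. If $|I|\geq b$, take all $J_i$ of size
$\lfloor|I|/b\rfloor$. The inequality then bounds $|I|$, and hence $r$. Thus
$|\Omega|\leq|S|^r$ is bounded.

\smallskip
\emph{Step 3.} Suppose that $G=S$ is non-abelian simple and not regular. Its centralizer
in $Q$ is trivial, for otherwise it would be transitive and $S$ would be regular. The
outer automorphism group of $S$ is solvable and $Q$ is perfect, so $Q=S$. By the
classification of finite simple groups we may assume that $S$ is of Lie type, of rank
$\rho$. We may also assume $|\Omega|>2/\varepsilon$.

The permutation character contains the trivial character once. So for each generator
$x$ there is a non-trivial irreducible $\chi$ with $|\chi(x)|\geq\varepsilon\chi(1)/2$.
Fact \ref{fact_char} gives $\log|x^S|\leq c^{-2}\rho\log(2/\varepsilon)$. The
centralizers of the generators have trivial intersection, so
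$$\log|S|\leq kc^{-2}\rho\log(2/\varepsilon).$$
By the order formulas, $\rho^2$ is at most an absolute constant times $\log|S|$.
Therefore $|S|$ is bounded, and so is $|\Omega|$.
\end{proof}

\begin{theorem}\label{thm_primitive}
Fix $g\geq4$ and $n\geq0$. There are only finitely many maximal subgroups
$H\subset\Gamma_{g,n}$ of finite index such that $M^H$ is not of general type and the
monodromy group of $H$ is not isomorphic to an alternating group.
\end{theorem}
\begin{proof}
By Theorem \ref{thm_density}, such a subgroup has $\tau(H)\geq\varepsilon_{g,n}$. The
group $\Gamma$ is perfect and is generated by a fixed number of non-separating twists,
so Proposition \ref{prop_group} bounds the index of $H$. A finitely generated group has
finitely many subgroups of bounded index.
\end{proof}

\end{document}
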